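# Synchronization of the stochastic sweeping process in the plane and a sharp inequality for an associated boundary energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two reflected Brownian motions driven by the same noise approach each other exponentially fast in every smooth bounded planar domain, whatever the number of holes. Outside a single smooth obstacle, they approach each other if and only if the obstacle is not an ellipse. This answers the questions of Burdzy, Chen and Jones and of Burdzy on the convergence of synchronous couplings. The proof combines the weighted hypomonotonicity estimate of stochastic sweeping process theory with a sharp lower bound for a boundary energy by a topological degree.

**Résumé.** Deux mouvements browniens réfléchis dirigés par le même bruit se rapprochent à vitesse exponentielle dans tout domaine plan borné et régulier. À l'extérieur d'un obstacle régulier, leur distance tend vers zéro si et seulement si l'obstacle n'est pas une ellipse.

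*Mathematics Subject Classification:* 60J65; 34A60; 60H10; 31A25.

*Keywords:* sweeping process; reflected Brownian motion; synchronous coupling; Lyapunov exponent; maximal surface.

**Contents**

1. Introduction
2. Preliminaries about prox-regular sets and harmonic functions
3. Recurrence and synchronization results for stochastic sweeping process
4. A sharp inequality for the boundary energy
5. Applications to particular sets

## 1. Introduction

This paper asks whether a stochastic sweeping process forgets its initial position. The question comes from the study of couplings of reflected Brownian motions, and the method comes from the well-posedness theory of differential inclusions. We review both subjects before stating the results.

**Stochastic sweeping process**

Let $C$ be a closed subset of a Euclidean space, $\mathrm N(C,\cdot)$ its proximal normal cone and $B$ a standard Brownian motion. The inclusion

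$$
dX_t+\mathrm N(C,X_t)\ni dB_t,\qquad X_t\in C, \tag{1.1}
$$

describes Brownian motion reflected in $C$. Equivalently, $X_t-B_t$ is swept by the moving set $C-B_t$, in the sense of J.J. Moreau [13]. Well-posedness is due to H. Tanaka [16] for convex sets, and to P.L. Lions and A.S. Sznitman [11] and Y. Saisho [14] for a large class of nonconvex sets.

F. Bernicot and J. Venel [1] extended this theory to moving prox-regular sets. They first solve a deterministic Skorohod problem for every continuous forcing. They then compare two solutions through the hypomonotonicity of the normal cone. Following [11], they absorb the defect of monotonicity by replacing $|x-y|$ with a weighted distance of the form

$$
|x-y|\,\exp\Big(\tfrac12\big[\Phi(x)+\Phi(y)\big]\Big), \tag{1.2}
$$

where $\Phi$ is chosen so that the reflection cannot increase it. This gives stability on bounded time intervals.

**Synchronous couplings**

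Two solutions $X,Y$ of (1.1) with the same $B$ form a *synchronous coupling*. In a convex set their distance is nonincreasing, and M. Cranston and Y. Le Jan [7, 8] studied whether it can vanish in finite time. A concave part of the boundary can increase the distance. K. Burdzy and Z.-Q. Chen [3] proved that it nevertheless tends to zero in planar polygonal domains and in certain Lipschitz domains.

The closest earlier work is that of K. Burdzy, Z.-Q. Chen and P. Jones [4]. To a smooth planar domain $D$ they attach the number

$$
\Lambda(D)=\int_{\partial D}\kappa(x)\,dx+\iint_{\partial D\times\partial D}\log\frac1{|\cos(\theta(x)-\theta(y))|}\,H(x,y)\,dx\,dy . \tag{1.3}
$$

Here $\theta$ is the angle of the tangent, $\kappa$ the curvature and $H$ the Brownian excursion kernel (see Section 2). For bounded $D$, under nondegeneracy conditions on the curvature, they show that $\Lambda(D)>0$ implies $t^{-1}\log|X_t-Y_t|\to-\Lambda(D)/(2|D|)$.

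The double integral is positive, and the first integral equals $2\pi(1-k)$ if $D$ has $k$ holes. Convergence therefore holds when there is at most one hole. With more holes the two terms compete, and outside a disc they cancel exactly. The following questions arose from [4]. They appear in Burdzy's list of open problems [2] and, to our knowledge, have remained unanswered.

1. Is there a smooth bounded planar domain in which $\limsup_{t\to\infty}|X_t-Y_t|>0$ with positive probability?
2. Does this happen outside a disc?

It is also asked in [4] whether $\Lambda(D)$ can be negative. In dimension three, convergence does fail in a large torus with a ball removed, by a theorem of K. Burdzy, Z.-Q. Chen and S. Pal [5].

**Framework and main results**

Throughout, $D\subset\mathbb R^2=\mathbb C$ is a connected open set. Its boundary is a nonempty finite union of disjoint $C^\infty$ Jordan curves, and $D$ lies on one side of each. Thus $D$ is either bounded or the exterior of finitely many obstacles. We set $C=\overline D$, and $X,Y$ solve (1.1) from two distinct points of $C$.

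**Theorem 1.1.** *If $D$ is bounded, then $\Lambda(D)\in(0,+\infty]$ and, almost surely,*

$$
\limsup_{t\to\infty}\frac{\log|X_t-Y_t|}{t}\le-\frac{\Lambda(D)}{2|D|}<0 .
$$

We call $D$ *exceptional* if $e^{-2i\theta}$ is the boundary value of a bounded holomorphic function on $D$.

**Theorem 1.2.** *Let $D$ be unbounded.*

*a) If $D$ is not exceptional, then $\Lambda(D)>0$ and $|X_t-Y_t|\to0$ almost surely.*

*b) If $D$ is exceptional, then $\Lambda(D)=0$ and, almost surely,*

$$
\liminf_{t\to\infty}|X_t-Y_t|=0,\qquad\limsup_{t\to\infty}|X_t-Y_t|=\infty .
$$

*c) The exterior of a single obstacle is exceptional if and only if its boundary is an ellipse, circles included.*

So the answer to the first question is no, and the answer to the second is yes.

In Section 3 we follow the scheme of [1], but let the weight $\Phi$ in (1.2) depend also on the direction of $x-y$. This turns the finite-time estimate into a long-time contraction whenever $\Lambda(D)>0$. The argument needs no condition on the curvature and does not use the results of [4]. In Section 4 we prove the inequality that determines the sign of $\Lambda(D)$, together with its equality case. The two theorems are deduced in Section 5.

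## 2. Preliminaries about prox-regular sets and harmonic functions

We orient $\partial D$ with $D$ on its left and integrate on it with respect to arc length $s$. The unit tangent is $\mathbf t=e^{i\theta}$, the inward normal is $\mathbf n=i\mathbf t$, and $\kappa=d\theta/ds$. We write $\partial_{\mathbf n}$ for the inward normal derivative, $\mathbb D$ for the unit disc, and $\langle x\rangle=(1+|x|^2)^{1/2}$. The notation $a\lesssim b$ means that $a$ is at most a constant times $b$.

Since $\partial D$ is smooth and compact, $C$ is uniformly prox-regular: for some $\eta>0$,

$$
\mathbf n(x)\cdot(x-y)\le\frac{|x-y|^2}{2\eta},\qquad x\in\partial D,\ y\in C. \tag{2.1}
$$

This inequality expresses the hypomonotonicity of the normal cone. The set $C$ is also admissible in the sense of [1, 11], because the normals near a boundary point are close to a fixed direction. We can therefore use the following result (see [11], [14] and [1, Section 3.1]).

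**Proposition 2.1.** *Let $x\in C$ and let $w:[0,\infty)\to\mathbb C$ be continuous, with $w(0)=0$. There is a unique continuous pair $(x(\cdot),L)$ such that*

$$
x(t)=x+w(t)+\int_0^t\mathbf n(x(s))\,dL(s)\in C,
$$

*where $L$ is nondecreasing, $L(0)=0$, and $dL$ is carried by $\{t:\ x(t)\in\partial D\}$. The map $(x,w)\mapsto x(\cdot)$ is continuous for uniform convergence on bounded intervals. If $w$ is Lipschitz, then so are $x(\cdot)$ and $L$.*

For Lipschitz $w$, the velocity $\dot x$ is tangent to $\partial D$ at almost every time of contact. Hence

$$
|\dot x|^2+\dot L^2=|\dot w|^2\quad\text{almost everywhere}. \tag{2.2}
$$

Taking $w=B$ defines the solutions of (1.1). By uniqueness, $(X,Y)$ is a strong Markov process, and its two components stay equal if they meet.

For a smooth function $g$ on $\partial D$, let $\widetilde g$ be its bounded harmonic extension, which is smooth up to the boundary. Let $H(x,y)$ be the inward normal derivative at $x$ of the Poisson kernel with pole $y$. It is symmetric and satisfies $0<H(x,y)\lesssim|x-y|^{-2}$. We use the classical Douglas formula

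$$
\mathcal D(g):=\int_D|\nabla\widetilde g|^2=\frac12\iint|g(x)-g(y)|^2H(x,y)\,dx\,dy, \tag{2.3}
$$

and the identity

$$
\partial_{\mathbf n}\widetilde g(x)=\int g(y)H(x,y)\,dy\qquad\text{if } g(y)=O(|y-x|^2). \tag{2.4}
$$

If $D$ is unbounded, the map $z\mapsto1/(z-z_0)$, with $z_0\notin C$, sends $D\cup\{\infty\}$ onto a smooth bounded domain. It preserves harmonic extensions and the measure $H\,dx\,dy$. In particular $|\nabla\widetilde g(x)|\lesssim\langle x\rangle^{-2}$.

**Definition 2.2.** Let $m$ be the probability density on $D$ which is constant if $D$ is bounded, and proportional to $\langle x\rangle^{-3}$ otherwise. The *clock* of the coupling is

$$
A_t=\frac12\int_0^t\big[m(X_s)+m(Y_s)\big]ds .
$$

For bounded $D$, we have $A_t=t/|D|$.

**Proposition 2.3.** *Let $p\in C^\infty(\overline D)$ and $g\in C^\infty(\partial D)$ satisfy $|p|\lesssim m$ and $\int_Dp+\int_{\partial D}g=0$. There is a bounded $\psi\in C^\infty(\overline D)$ with*

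$$
\Delta\psi=p,\qquad\partial_{\mathbf n}\psi=g,\qquad|\nabla\psi|^2\lesssim m .
$$

**Proof:** For bounded $D$ this is the usual Neumann problem. Otherwise, extend $p$ smoothly into the obstacles so that $\int_{\mathbb C}p=0$, and let $\psi_0$ be its logarithmic potential. For large $x$,

$$
|\nabla\psi_0(x)|\lesssim\int\frac{|y|}{|x|\,|x-y|}\,|p(y)|\,dy\lesssim\frac{\log|x|}{|x|^2}.
$$

So $\psi_0$ is bounded and $|\nabla\psi_0|^2\lesssim m$. The function $g-\partial_{\mathbf n}\psi_0$ has zero integral on $\partial D$. By inversion, it is the normal derivative of a bounded harmonic function, which we add to $\psi_0$. ∎

## 3. Recurrence and synchronization results for stochastic sweeping process

We first show that a suitable deterministic forcing brings any two points together. We then turn to the Brownian forcing.

### 3.1. Deterministic Skorohod problem: a gathering property

**Proposition 3.1.** *For all $x_0,y_0\in C$ and $r>0$, there are a continuous forcing $w$ and a time $T$ such that the solutions starting from $x_0$ and $y_0$ satisfy $|x(T)-y(T)|<r$.*

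The pursuit argument below has a discrete counterpart for particles in a maze [12].

**Proof:** Let $\Sigma$ be the closure of the set of pairs reachable from $(x_0,y_0)$. By Proposition 2.1, $\Sigma$ is invariant under every forcing. Let $\varrho(x,y)$ be the length of a shortest path from $x$ to $y$ in $C$. This is a continuous function. Set

$$
\varrho_0=\inf_\Sigma\varrho,\qquad\Sigma'=\Sigma\cap\{\varrho\le\varrho_0+1\},
$$

and suppose that $\varrho_0>0$.

**First case: $\Sigma'$ is bounded.** The infimum is attained at some $(x,y)$. Let $\gamma$ be a unit-speed shortest path from $x$ to $y$, and use the forcing $w=\gamma-x$. The first point follows $\gamma$ and arrives at $y$. The second goes from $y$ to some $y'$. By (2.2), its path has length at most $\varrho_0$, with equality only if it feels no reaction.

Since $(y,y')\in\Sigma$, equality holds. Thus $y'=y+(y-x)$, and $(y,y')$ is again a minimizing pair. Iterating gives an unbounded sequence in $\Sigma'$, a contradiction.

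**Second case: $\Sigma'$ is unbounded.** Choose $(x,y)\in\Sigma'$ very far from the obstacles and put $v=x-y$. Let $z$ maximize $z\cdot v$ on $\partial D$, so that $\mathbf n(z)=v/|v|$. Translate the pair, staying far from the obstacles, until $y$ lies on the ray $z+\mathbb R_+v$. Then push in the direction $-v$. The second point stops at $z$ and the first one joins it there. Hence $\varrho_0=0$, again a contradiction. ∎

### 3.2. Two solutions with the same stochastic perturbation

**Theorem 3.2.** *If $\Lambda(D)>0$, then almost surely $A_t\to\infty$ and*

$$
\limsup_{t\to\infty}\frac{\log|X_t-Y_t|}{A_t}\le-\frac{\Lambda(D)}2 .
$$

The theorem follows from two propositions, whose proofs come afterwards. The first one provides the direction-dependent version of (1.2).

**Proposition 3.3.** *Let $0<\lambda'<\Lambda(D)$. There are $\lambda>\lambda'$, $r_0>0$ and a bounded smooth function $\Phi$ on $C\times(\mathbb R/\pi\mathbb Z)$ with*

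$$
\Delta_x\Phi=-\lambda m,\qquad|\nabla_x\Phi|^2\lesssim m,
$$

*such that the symmetric function*

$$
V(x,y)=\log|x-y|+\tfrac12\big[\Phi(x,a)+\Phi(y,a)\big],\qquad a=\arg(x-y),
$$

*satisfies $\mathbf n(x)\cdot\nabla_xV(x,y)\le0$ whenever $x\in\partial D$, $y\in C$ and $0<|x-y|\le r_0$.*

**Proposition 3.4.** *Whatever the value of $\Lambda(D)$, almost surely $A_t\to\infty$ and $\liminf_{t\to\infty}|X_t-Y_t|=0$.*

**Proof of Theorem 3.2:** Fix $0<\lambda'<\Lambda(D)$ and apply Proposition 3.3. A common translation of $x$ and $y$ changes neither $|x-y|$ nor $a$. As long as $0<|X_t-Y_t|<r_0$, the two reflection terms in Itô's formula are nonpositive, and so

$$
V(X_t,Y_t)\le V(X_0,Y_0)+M_t-\frac\lambda2A_t .
$$

Here $M$ is a continuous martingale with $M_0=0$ and $\langle M\rangle_t\le K_1A_t$ for a constant $K_1$. Put $c=(\lambda-\lambda')/K_1$. The maximal inequality for $\exp(cM-c^2\langle M\rangle/2)$ gives

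$$
\mathbb P\Big(\sup_t\Big[M_t-\frac{\lambda-\lambda'}2A_t\Big]\ge b\Big)\le e^{-cb}.
$$

Choose $b$ with $e^{-cb}\le1/2$, and then $r_1>0$ with $\log r_1+2\|\Phi\|_\infty+b<\log r_0$. If $|X_0-Y_0|\le r_1$, then with probability at least $1/2$,

$$
|X_t-Y_t|<r_0\,e^{-\lambda'A_t/2}\qquad\text{for all }t\ge0. \tag{3.1}
$$

The bound is trivial after a meeting time.

From arbitrary initial points, we wait until the distance is at most $r_1$ and restart the clock. If (3.1) fails, it does so at a finite stopping time, and we begin again. Each waiting time is finite by Proposition 3.4. By the strong Markov property, almost surely one attempt succeeds. The upper limit in the theorem is therefore at most $-\lambda'/2$. We let $\lambda'$ increase to $\Lambda(D)$. ∎

**Proof of Proposition 3.3:**

**First step: construction of the weight.** For $0<\varepsilon<1$, set

$$
\ell(\delta)=\tfrac12\log(\cos^2\delta+\varepsilon\sin^2\delta).
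$$

Let $h(\cdot,a)$ be the bounded harmonic extension of $\ell(a-\theta(\cdot))$. It is bounded and smooth in $(x,a)$, and $|\nabla_xh|^2\lesssim m$ uniformly in $a$. By (2.4),

$$
j(x):=-\partial_{\mathbf n}h(x,a)\big|_{a=\theta(x)}=-\int\ell(\theta(x)-\theta(y))H(x,y)\,dy .
$$

By monotone convergence, $\int(\kappa+j)\to\Lambda(D)$ as $\varepsilon\to0$. Let $K=1+1/\eta+\max|\kappa|$, and fix $\varepsilon$ so small that

$$
\lambda:=\int_{\partial D}(\kappa+j-K\varepsilon)>\lambda'.
$$

Proposition 2.3 gives $\psi$ with $\Delta\psi=-\lambda m$ and $\partial_{\mathbf n}\psi=\kappa+j-K\varepsilon$. We take $\Phi(x,a)=h(x,a)+\psi(x)$.

**Second step: the boundary inequality.** Let $x\in\partial D$, and write $x-y=re^{ia}$ and $\delta=a-\theta(x)$. When $x$ moves in the direction $\mathbf n(x)$, the derivatives of $r$ and $a$ are $\sin\delta$ and $r^{-1}\cos\delta$. Moreover $\partial_ah(x,a)=\ell'(\delta)$ and

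$$
\sin\delta+\ell'(\delta)\cos\delta=\frac{\varepsilon\sin\delta}{\cos^2\delta+\varepsilon\sin^2\delta}.
$$

Hence $\mathbf n(x)\cdot\nabla_xV=I+II+III$, where

$$
I=\frac{\varepsilon\sin\delta}{r(\cos^2\delta+\varepsilon\sin^2\delta)},\qquad
II=\frac{\cos\delta}{2r}\big[\partial_ah(y,a)-\partial_ah(x,a)\big],\qquad
III=\frac12\partial_{\mathbf n}\Phi(x,a).
$$

The terms $II$ and $III$ are bounded for $r\le1$. The hypomonotonicity inequality (2.1) reads $\sin\delta\le r/(2\eta)$.

Suppose that the sum is positive along a sequence with $r\to0$. We may assume that $x$ and $e^{ia}$ converge. The limit of $\sin\delta$ is nonpositive. If it were negative, $I$ would tend to $-\infty$. So $\sin\delta\to0$, and $\limsup I\le\varepsilon/(2\eta)$.

It follows also that $e^{ia}\cos\delta\to\mathbf t(x)$, and that $a\to\theta(x)$ modulo $\pi$. Differentiating $\partial_ah=\ell'(a-\theta)$ along the boundary, we get

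$$
II\to\tfrac12\kappa(x)\ell''(0)=-\tfrac12(1-\varepsilon)\kappa(x),\qquad III\to\tfrac12\big(\kappa(x)-K\varepsilon\big).
$$

The upper limit of the sum is thus at most $\frac\varepsilon2(1/\eta+\kappa(x)-K)\le-\varepsilon/2$. This contradiction proves the existence of $r_0$. ∎

**Proof of Proposition 3.4:**

**First step: the clock diverges.** Only unbounded $D$ needs an argument. Away from $\partial D$, the process $X$ moves as a planar Brownian motion, so it visits $\partial D$ at arbitrarily large times. By Proposition 2.1 and compactness, after each visit it has a probability bounded below of staying within distance $1$ of $\partial D$ for a unit of time. The conditional Borel–Cantelli lemma gives $A_t\to\infty$.

**Second step: the pair visits a fixed compact set at arbitrarily large times.** Again we may assume that $D$ is unbounded. Since $\int_{\partial D}\mathbf n=0$, there is a bounded harmonic map $\chi=(\chi_1,\chi_2)$ with $\partial_{\mathbf n}\chi=-\mathbf n$. The process

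$$
Z=X+\chi(X)-Y-\chi(Y)
$$

differs from $X-Y$ by a bounded amount, and $dZ_i=(\nabla\chi_i(X)-\nabla\chi_i(Y))\cdot dB$.

The matrix $Q_{ij}=\int_D\nabla\chi_i\cdot\nabla\chi_j$ is positive definite, because no nontrivial combination of $\chi_1$ and $\chi_2$ is constant. Let $\gamma_{ij}$ be given by Proposition 2.3, with

$$
\Delta\gamma_{ij}=Q_{ij}\,m-\nabla\chi_i\cdot\nabla\chi_j,\qquad\partial_{\mathbf n}\gamma_{ij}=0 .
$$

Put $|z|_Q=|Q^{-1/2}z|$ and $f(z)=\log|z|_Q-|z|_Q^{-1/2}$. Then $\sum Q_{ij}\partial_{ij}f=-\frac14|z|_Q^{-5/2}$, and the derivatives of $f$ of order $k\ge1$ are $O(|z|^{-k})$ at infinity. Consider

$$
W=f(Z)+\sum_{i,j}\partial_{ij}f(Z)\big[\gamma_{ij}(X)+\gamma_{ij}(Y)\big].
$$

Itô's formula for $W$ contains no reflection term. For large $|Z|$ we have $\max(\langle X\rangle,\langle Y\rangle)\gtrsim|Z|$, and so

$$
|\nabla\chi(X)|\,|\nabla\chi(Y)|\lesssim\langle X\rangle^{-2}\langle Y\rangle^{-2}\lesssim|Z|^{-1}\big[m(X)+m(Y)\big].
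$$

Using also $|\nabla\chi|^2+|\nabla\gamma_{ij}|^2\lesssim m$, we find that the drift of $W$ is

$$
\Big(-\tfrac14|Z|_Q^{-5/2}+O(|Z|^{-3})\Big)\,dA .
$$

Hence there are $R_0,c>0$ such that, while $|Z|\ge R_0$, the process $W$ is a nonnegative local supermartingale with drift at most $-c|Z|^{-5/2}dA$.

On the event that $|Z|$ stays above $R_0$ after a given time, $W$ converges and its total drift is finite. Then $Z$ is bounded, and so $A_\infty<\infty$. By the first step this event is negligible. Thus $|X-Y|$ returns below a fixed constant at arbitrarily large times. After each return, $X-Y$ stays constant until one of the two points meets $\partial D$, which happens in finite time. At that moment the pair lies in a fixed compact set $\mathcal K$.

**Third step: approach to the diagonal.** If $D$ is bounded, take $\mathcal K=C\times C$. Fix $r>0$. Proposition 3.1 gives a gathering forcing for each pair of $\mathcal K$. By Proposition 2.1, all nearby forcings also work for all nearby pairs. Wiener measure has full support, so compactness gives $T,p>0$ such that, from any pair of $\mathcal K$, the distance falls below $r$ before time $T$ with probability at least $p$. By the second step and the strong Markov property, the distance falls below $r$ at arbitrarily large times. ∎

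**Remark 3.5.** Test functions that are anisotropic in $x-y$ are used to prove uniqueness for oblique reflection in [9, 11]. Here the anisotropy serves another purpose: it records the contraction caused by arriving at the boundary with a difference $X-Y$ that is not tangent.

## 4. A sharp inequality for the boundary energy

For a smooth map $u:\partial D\to\partial\mathbb D$, let $\deg u$ be the sum of its degrees on the oriented components of $\partial D$, and set

$$
\mathcal E(u)=\iint\log\frac2{|u(x)+u(y)|}\,H(x,y)\,dx\,dy\in[0,+\infty].
$$

**Theorem 4.1.** *We have $\mathcal E(u)\ge\pi\deg u$. Equality holds if and only if $\widetilde u$ is holomorphic.*

The energy $\mathcal E$ is an alternating sum of Dirichlet integrals, so the usual comparison between energy and area cannot be applied term by term. We will regroup the sum into blocks with two positive terms and one negative term. Each block is then controlled by a surface in Minkowski space, described in the next proposition.

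For $0<\alpha<\pi/2$, divide the unit circle into the arcs

$$
I_1=\{e^{i\phi}:|\phi|<\alpha\},\quad I_2=\{e^{i\phi}:\alpha<\phi<\pi-\alpha\},\quad I_3=-I_1,\quad I_4=-I_2 .
$$

Let $\omega_j(\zeta)$ be the harmonic measure of $I_j$ seen from $\zeta\in\mathbb D$, and define

$$
f_1=\frac{\omega_1-\omega_3}{\sin\alpha},\qquad f_2=\frac{\omega_2-\omega_4}{\cos\alpha},\qquad f_3=\frac{\omega_1+\omega_3-2\alpha/\pi}{\sin\alpha\cos\alpha}.
$$

The Fourier series of the indicator of an arc gives, with sums over $k\ge1$,

$$
\begin{gathered}
f_1=\frac4\pi\operatorname{Re}\sum_{k\text{ odd}}\frac{\sin k\alpha}{k\sin\alpha}\zeta^k,\qquad
f_2=\frac4\pi\operatorname{Im}\sum_{k\text{ odd}}\frac{\cos k\alpha}{k\cos\alpha}\zeta^k,\\
f_3=\frac4\pi\operatorname{Re}\sum_{k\text{ even}}\frac{\sin k\alpha}{k\sin\alpha\cos\alpha}\zeta^k .
\end{gathered}\tag{4.1}
$$

**Proposition 4.2.** *The map $F=f_1+if_2$ is a diffeomorphism of $\mathbb D$ onto the open rhombus $\{x_1+ix_2:\ |x_1|\sin\alpha+|x_2|\cos\alpha<1\}$. Moreover there is a smooth function $\sigma>0$ on $\mathbb D$ such that*

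$$
df_1^2+df_2^2-df_3^2=\sigma(\zeta)\,|d\zeta|^2. \tag{4.2}
$$

For the equality case we also need a characterization of harmonic measures.

**Lemma 4.3.** *Let $\mu$ be a probability measure on $\partial\mathbb D$ with full support. Suppose that, for any four distinct points $a,b,-a,-b$ which are not atoms, the four arcs they determine have the same masses under $\mu$ as under the harmonic measure seen from some point of $\mathbb D$. This point may depend on $a$ and $b$. Then $\mu$ is the harmonic measure seen from a single point.*

Both statements are proved after the theorem.

**Proof of Theorem 4.1:** By inversion we may assume that $D$ is bounded. Write $\nu=\deg u$. For a complex-valued map $g$ with Jacobian $J_g$, recall that

$$
|\nabla g|^2=2J_g+4|\bar\partial g|^2 . \tag{4.3}
$$

**First step: expansion of the energy.** By (4.3) and Stokes' formula,

$$
e_k:=\frac{\mathcal D(u^k)}k-2\pi\nu=\frac4k\int_D\big|\bar\partial\,\widetilde{u^k}\big|^2\ge0 .
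$$

By (2.3), $e_k=O(k)$, so all the series below converge absolutely. For $0<q<1$ and $|w|=1$,

$$
-\frac12\log\Big(1-\frac q{(1+q)^2}|1-w|^2\Big)=\log\frac{1+q}{|1+qw|}=\sum_{k\ge1}(-1)^{k+1}\frac{q^k}{2k}|1-w^k|^2 .
$$

This quantity increases to $\log(2/|1+w|)$ as $q\uparrow1$. We take $w=u(x)\overline{u(y)}$ and integrate against $H$. By (2.3), the result is $\frac{2\pi\nu q}{1+q}+\sum(-1)^{k+1}q^ke_k$. Setting $q=r^2$ and using monotone convergence, we obtain

$$
\mathcal E(u)-\pi\nu=\lim_{r\uparrow1}\sum_{k\ge1}(-1)^{k+1}r^{2k}e_k . \tag{4.4}
$$

**Second step: a family of nonnegative blocks.** Fix $\alpha\in(0,\pi/2)$, $\beta\in[0,2\pi]$ and $r\in(0,1)$. Put $v=re^{i\beta}u$ and

$$
G_r(\alpha,\beta)=\mathcal D(f_1(v))+\mathcal D(f_2(v))-\mathcal D(f_3(v))-2\nu\int_{r\mathbb D}\sigma .
$$

The harmonic extension of $F(v)$ takes its values in the convex hull of $F(r\partial\mathbb D)$, which is a compact subset of the rhombus. We can therefore define smooth maps on $\overline D$ by

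$$
U_r=F^{-1}\big(\widetilde{F(v)}\big),\qquad R_r=f_3(U_r)-\widetilde{f_3(v)} .
$$

On $\partial D$ we have $U_r=v$ and $R_r=0$. The functions $f_1(U_r)$ and $f_2(U_r)$ are harmonic by construction, whereas

$$
\int_D|\nabla(f_3\circ U_r)|^2=\mathcal D(f_3(v))+\int_D|\nabla R_r|^2 .
$$

By (4.2), the first three terms of $G_r$ thus add up to $\int_D\sigma(U_r)|\nabla U_r|^2+\int_D|\nabla R_r|^2$. Stokes' formula, applied to a primitive of the area form with density $\sigma$, gives $\int_D\sigma(U_r)J_{U_r}=\nu\int_{r\mathbb D}\sigma$. With (4.3), we arrive at

$$
G_r(\alpha,\beta)=\int_D\Big(4\sigma(U_r)|\bar\partial U_r|^2+|\nabla R_r|^2\Big)\ge0 . \tag{4.5}
$$

**Third step: averaging the blocks.** If $f=\operatorname{Re}\sum_{k\ge1}c_k\zeta^k$ is harmonic in $\mathbb D$, then

$$
\frac1{2\pi}\int_0^{2\pi}\mathcal D\big(f(re^{i\beta}u)\big)\,d\beta=\frac12\sum|c_k|^2r^{2k}\mathcal D(u^k),\qquad
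\int_{r\mathbb D}|\nabla f|^2=\pi\sum k|c_k|^2r^{2k}.
$$

The trace of (4.2) is $2\sigma=|\nabla f_1|^2+|\nabla f_2|^2-|\nabla f_3|^2$. Hence (4.1) gives

$$
\int_0^{2\pi}G_r(\alpha,\beta)\,d\beta=\frac{16}\pi\sum_{k\ge1}(-1)^{k+1}\frac{b_k(\alpha)}k\,r^{2k}e_k,
$$

where

$$
b_k(\alpha)=\frac{\sin^2k\alpha}{\sin^2\alpha}+\frac{\cos^2k\alpha}{\cos^2\alpha}\quad(k\text{ odd}),\qquad
b_k(\alpha)=\frac{\sin^2k\alpha}{\sin^2\alpha}+\frac{\sin^2k\alpha}{\cos^2\alpha}\quad(k\text{ even}).
$$

In both cases, the substitution $\alpha\mapsto\pi/2-\alpha$ exchanges the two summands. The first is a Fejér kernel, whose integral over $(0,\pi/2)$ is $k\pi/2$. So $\int_0^{\pi/2}b_k=k\pi$, and

$$
\int_0^{\pi/2}\!\!\int_0^{2\pi}G_r(\alpha,\beta)\,d\beta\,d\alpha=16\sum_{k\ge1}(-1)^{k+1}r^{2k}e_k . \tag{4.6}
$$

The inequality follows from (4.4), (4.5) and (4.6).

**Fourth step: the equality case.** If $\widetilde u$ is holomorphic, then $\widetilde{u^k}=\widetilde u^{\,k}$. Every $e_k$ vanishes, and equality holds.

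Conversely, assume equality. If $\nu\le0$, then $\mathcal E(u)=0$ and $u$ is constant. So let $\nu>0$, in which case $u$ is onto. For $z\in D$, let $\mu_z$ be the image under $u$ of the harmonic measure of $D$ seen from $z$. It has full support, and its countable set of atoms does not depend on $z$.

Call $(\alpha,\beta)$ regular if no endpoint of the arcs $e^{-i\beta}I_j$ is an atom. For such parameters, dominated convergence gives

$$
\widetilde{\omega_j(v)}(z)\longrightarrow\mu_z(e^{-i\beta}I_j)\qquad(r\uparrow1).
$$

These harmonic functions are uniformly bounded, so the convergence holds in $C^1_{\rm loc}(D)$. The four limits are positive and have sum $1$. The limit of $\widetilde{F(v)}$ therefore lies in the open rhombus, and $U_r$, $R_r$ converge in $C^1_{\rm loc}(D)$ to maps $U:D\to\mathbb D$ and $R$.

By assumption, the integral in (4.6) tends to zero. Poincaré's inequality gives $\int R_r^2\lesssim\int|\nabla R_r|^2$. From (4.5) and Fatou's lemma we deduce that

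$$
\bar\partial U=0\quad\text{and}\quad R=0\qquad\text{for almost every }(\alpha,\beta).
$$

For fixed $z$, the value $R(z)$ depends continuously on the regular parameters, so it vanishes for all of them. Four masses with sum $1$ are determined by the three combinations that define $f_1,f_2,f_3$. Consequently

$$
\mu_z(e^{-i\beta}I_j)=\omega_j(U(z)),\qquad j=1,\dots,4 .
$$

By Lemma 4.3, $\mu_z$ is the harmonic measure of $\mathbb D$ seen from one point. This point must be its barycentre $\widetilde u(z)$. Since $F$ is injective, $U=e^{i\beta}\widetilde u$. Hence $\widetilde u$ is holomorphic. ∎

**Proof of Proposition 4.2:** The polynomial $P(\zeta)=1-2\zeta^2\cos2\alpha+\zeta^4$ has no zero in $\mathbb D$. Set $\vartheta=4\,d\zeta/(\pi P)$. Differentiating (4.1) and summing the geometric series gives

$$
df_1=\operatorname{Re}\big[(1+\zeta^2)\vartheta\big],\qquad df_2=\operatorname{Im}\big[(1-\zeta^2)\vartheta\big],\qquad df_3=\operatorname{Re}\big[2\zeta\vartheta\big].
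$$

Thus $dF=\vartheta+\overline{\zeta^2\vartheta}$ and $|dF|^2-df_3^2=(1-|\zeta|^2)^2|\vartheta|^2$. This proves (4.2). It also shows that the Jacobian of $F$ is $16(1-|\zeta|^4)/(\pi^2|P|^2)>0$. Next,

$$
|f_1|\sin\alpha+|f_2|\cos\alpha=1-2\min(\omega_1,\omega_3)-2\min(\omega_2,\omega_4).
$$

The right side is less than $1$. It tends to $1$ as $|\zeta|\to1$, because opposite arcs have disjoint closures. So $F$ is a proper local diffeomorphism from $\mathbb D$ to the rhombus, hence a covering map. The rhombus is simply connected, and $F$ is a diffeomorphism. ∎

**Proof of Lemma 4.3:** After a rotation, we may assume that $\pm1,\pm i$ are not atoms. For $0\le\phi<2\pi$, define

$$
g(e^{i\phi})=\exp\big(2\pi i\,\mu\{e^{is}:0\le s\le\phi\}\big).
$$

This map is injective and preserves cyclic order. Harmonic measure seen from $\zeta$ is the pullback of normalized arc length by any automorphism of $\mathbb D$ that sends $\zeta$ to $0$. The hypothesis therefore says that, on each quadruple $\{\pm a,\pm b\}$ of non-atoms, $g$ agrees with some automorphism. In particular there is an automorphism $M$ such that $g_1=M^{-1}\circ g$ fixes $\pm1$ and $\pm i$.

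Let $\pm b$ be two other non-atoms. Automorphisms preserve angles. So the hyperbolic geodesic joining $g_1(b)$ to $g_1(-b)$ crosses each of the two coordinate diameters at the same angle as the diameter $[-b,b]$ does. The two acute angles add up to $\pi/2$.

If this geodesic missed the origin, it would form with the coordinate diameters a hyperbolic triangle of angle sum at least $\pi$, which is impossible. It is therefore a diameter. Its angles and the cyclic order then force $g_1(b)=b$.

Thus $g=M$ outside a countable set, and $\mu$ is the harmonic measure seen from $M^{-1}(0)$. ∎

**Remark 4.4.** The surface $(f_1,f_2,f_3)$ is not new. It is a maximal surface in Minkowski space bounded by four lightlike segments, and the formulas for $df_j$ are its Weierstrass representation [10]. A surface of this kind appears in the study of the Aztec diamond [6], and the univalence of harmonic extensions of step functions is studied in [15]. The new points here are the identities (4.5) and (4.6).

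## 5. Applications to particular sets

We apply Theorem 4.1 to $u=\bar{\mathbf t}^{\,2}=e^{-2i\theta}$. For this map,

$$
|u(x)+u(y)|=2|\cos(\theta(x)-\theta(y))|,\qquad\pi\deg u=-\int_{\partial D}\kappa .
$$

Hence $\Lambda(D)=\mathcal E(u)-\pi\deg u$, and we obtain the following.

**Corollary 5.1.** *We always have $\Lambda(D)\ge0$, with equality if and only if $D$ is exceptional.*

It remains to study the exceptional sets. For such a set, let $g$ be the bounded holomorphic extension of $\bar{\mathbf t}^{\,2}$. Along the boundary,

$$
g(z)\,dz=d\bar z . \tag{5.1}
$$

All the periods of $g$ therefore vanish, and $g$ has a single-valued primitive $S$. The function $S-\bar z$ is constant on each boundary curve. If $D$ is unbounded, the maximum principle gives $|g|<1$ on $D\cup\{\infty\}$, and $S(z)=g(\infty)z+O(1)$ at infinity.

**Proposition 5.2.** *A bounded domain is never exceptional. The exterior of one obstacle is exceptional if and only if its boundary is an ellipse.*

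**Proof:** If $D$ were bounded and exceptional, Cauchy's theorem and (5.1) would give

$$
0=\int_{\partial D}z\,g(z)\,dz=\int_{\partial D}z\,d\bar z=-2i|D| ,
$$

which is absurd.

For one obstacle, let $\varphi(\zeta)=c\zeta+\sum_{k\ge0}c_k\zeta^{-k}$ map $\{|\zeta|>1\}$ conformally onto $D$. If $D$ is exceptional, we normalize $S$ so that $S=\bar z$ on $\partial D$. The Laurent series of $S\circ\varphi$ contains no power greater than $1$, and it equals $\overline\varphi$ on the unit circle. Hence $c_k=0$ for $k\ge2$, and $\partial D$ is an ellipse.

Conversely, for an ellipse we have $\varphi=c\zeta+c_0+c_1/\zeta$ with $|c_1|<|c|$. Define $S$ by $S\circ\varphi=\bar c/\zeta+\bar c_0+\bar c_1\zeta$. Then $S=\bar z$ on $\partial D$, so the bounded holomorphic function $S'$ extends $\bar{\mathbf t}^{\,2}$. ∎

**Proposition 5.3.** *If $D$ is exceptional, then almost surely $X_t\ne Y_t$ for all $t$, and $\limsup_{t\to\infty}|X_t-Y_t|=\infty$.*

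**Proof:** Let $\Psi(z)=\bar z+S(z)$. This function is harmonic and Lipschitz on $C$. On the boundary,

$$
\partial_{\mathbf n}\Psi=\bar{\mathbf n}+\bar{\mathbf t}^{\,2}\mathbf n=0 .
$$

We regard $B$ as a complex Brownian motion. Itô's formula gives $d\Psi(X)=d\bar B+g(X)\,dB$, and likewise for $Y$. The difference $\Xi=\Psi(X)-\Psi(Y)$ therefore satisfies

$$
d\Xi=\big(g(X)-g(Y)\big)\,dB .
$$

So $\Xi$ is a conformal martingale, that is, a time-changed planar Brownian motion. By Lemma 5.4 below, $\Xi_0\ne0$. Points are polar in the plane, so $\Xi$ never vanishes.

If the time change had a finite limit, $\Xi_t$ would converge to a nonzero value. This is excluded by Proposition 3.4, because $|\Xi|\lesssim|X-Y|$. The time change thus tends to infinity. Hence $\Xi$ is unbounded, and so is $X-Y$. ∎

**Lemma 5.4.** *The map $\Psi$ is injective on $C$.*

**Proof:** On the boundary of each obstacle, $\Theta=\overline\Psi=z+\bar S$ equals $2z$ plus a constant. We extend it inside the obstacle by the same formula. The resulting map $\Theta:\mathbb C\to\mathbb C$ is continuous. It is proper and has degree one, since $\Theta(z)=z+\overline{g(\infty)z}+O(1)$ with $|g(\infty)|<1$.

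Its Jacobian is $1-|g|^2>0$ in $D$ and $4$ inside the obstacles. Each point outside the null set $\Theta(\partial D)$ therefore has exactly one preimage. Since $\Theta$ is open on $\mathbb C\setminus\partial D$, it is injective there. It is also injective on each boundary curve, so all its fibres are finite.

The image of any neighbourhood of any point contains values outside $\Theta(\partial D)$, and their preimages count positively. The local degree is thus at least one at every point. The local degrees over a fibre add up to one, so each fibre is a single point. ∎

**Remark 5.5.** Outside the unit disc, $\Psi(z)=\bar z+1/z$ is visibly injective. The second question of the introduction is then answered by the single observation that $\bar X+1/X-\bar Y-1/Y$ is a conformal martingale which starts away from zero, and so cannot converge to zero.

**Conclusion:** If $D$ is bounded, Corollary 5.1 and Proposition 5.2 give $\Lambda(D)>0$. Theorem 3.2, with $A_t=t/|D|$, then proves Theorem 1.1. In Theorem 1.2, part a) follows from Corollary 5.1 and Theorem 3.2. Part b) follows from Corollary 5.1 and Propositions 3.4 and 5.3. Part c) is contained in Proposition 5.2. ∎

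We close with the mechanical meaning of Theorem 1.1. Place finitely many non-interacting point grains on a table, inside a smooth rigid frame $C$ with any number of inner pillars. Translate the frame along the path $-B$. A grain moves only when the frame pushes it, so its position solves the sweeping process

$$
d\xi_t+\mathrm N(C-B_t,\xi_t)\ni0 .
$$

Since $\xi+B$ solves (1.1), Theorem 1.1 applies to each pair of grains.

**Corollary 5.6.** *For every smooth bounded connected frame and all initial positions, almost surely*

$$
\limsup_{t\to\infty}\frac1t\log\max_{i,j}|\xi^i_t-\xi^j_t|\le-\frac{\Lambda(D)}{2|D|}<0 .
$$
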